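\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Hyp}{{\mathbf H}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\lier}{{\mathfrak r}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Pattern Rigidity in Symmetric Spaces:\\ Arbitrary Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

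\begin{abstract}
Let $X$ be a symmetric space of noncompact type other than the hyperbolic plane. Let $\Gamma_1,\Gamma_2$ be irreducible uniform lattices of isometries of $X$, and let $H_i\subset\Gamma_i$ be \emph{any} infinite subgroups of infinite index. We show that a quasi-isometry pairing the cosets of $H_1$ with those of $H_2$ lies at bounded distance from an isometry that makes the two lattices commensurable. This extends the pattern rigidity theorems of Schwartz, Biswas--Mj and Biswas, in which $X$ has rank one and $H_i$ is quasiconvex, and it settles the remaining complex hyperbolic cases. Unless $X$ is a product of hyperbolic planes, the lattices may be non-uniform, and it suffices that one pattern be carried \emph{into} the other. We deduce quasi-isometric rigidity results for graphs of lattices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Results}
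Gromov's programme \cite{gromov} asks how much of a finitely generated group can be read off from its large scale geometry. For a uniform lattice one can read off the symmetric space, but one cannot tell apart two lattices acting on the same space. It is natural to try to recover the lattice itself by also keeping track of the cosets of a subgroup. The same problem arises at the vertices of a graph of groups, where the edge groups supply the subgroups.

Throughout, $X$ is a symmetric space of noncompact type with the metric given by the Killing form, $o\in X$ is a base point, and $G$ is the identity component of $\Isom(X)$.

\begin{defn}
A {\bf symmetric pattern} for a lattice $\Gamma\subset\Isom(X)$ is the family of all sets $\gamma Ho$, where $\gamma\in\Gamma$ and $H$ runs through a non-empty finite collection of infinite subgroups of infinite index in $\Gamma$.

Let $\JJ_1,\JJ_2$ be families of subsets of $X$. A quasi-isometry $q$ of $X$ {\bf carries $\JJ_1$ into $\JJ_2$} (with constant $C$) if for each $J\in\JJ_1$ the set $q(J)$ lies in the $C$-neighborhood of some member of $\JJ_2$. It {\bf pairs} $\JJ_1$ with $\JJ_2$ if, in addition, a coarse inverse of $q$ carries $\JJ_2$ into $\JJ_1$.

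Given lattices $\Gamma_1,\Gamma_2$, a {\bf commensuration} is an isometry $g$ such that $g\Gamma_1g^{-1}\cap\Gamma_2$ has finite index in both $g\Gamma_1g^{-1}$ and $\Gamma_2$.
\end{defn}

Mosher, Sageev and Whyte \cite{msw} gave the name \emph{pattern rigidity} to a positive answer to the following.

\begin{question}\label{motvn}
Is a quasi-isometry that pairs symmetric patterns for $\Gamma_1$ and $\Gamma_2$ at bounded distance from a commensuration?
\end{question}

The subject begins with Schwartz, who treated patterns of horoballs \cite{schwartz1} and of geodesics \cite{schwartz2}. Biswas and Mj \cite{bm} used fixed point theory to handle quasiconvex subgroups of uniform rank one lattices that are codimension one duality groups or odd-dimensional Poincar\'e duality groups, along with some related classes. Biswas \cite{biswas} then dealt with all quasiconvex subgroups of uniform lattices in \emph{real} hyperbolic space of dimension at least three. Mj \cite{mj-hs} obtained results for hyperbolic Poincar\'e duality groups and codimension one filling subgroups, under a bound on conformal dimension. Outside the quasiconvex setting, the fiber groups of hyperbolic $3$-manifolds are covered by Farb and Mosher \cite{fm}.

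As far as we know, this left the question open for such simple quasiconvex subgroups of complex hyperbolic lattices as malnormal free groups of rank two. It also left it open for general non-quasiconvex subgroups, already in $\Hyp^3$, and for irreducible lattices in products of hyperbolic spaces. Our main theorem answers it in all these cases.

\begin{theorem}\label{omni}
Suppose that $X$ is not the hyperbolic plane. For $i=1,2$, let $\Gamma_i\subset\Isom(X)$ be an irreducible uniform lattice and $\JJ_i$ a symmetric pattern for $\Gamma_i$. Then every quasi-isometry of $X$ that pairs $\JJ_1$ with $\JJ_2$ lies at bounded distance from a commensuration.
\end{theorem}

The subgroups need not be quasiconvex or finitely generated, and they may be normal. None of the restrictions on $X$, on reducibility or on the subgroups can be dropped. In $\Hyp^2$ the lift of a Dehn twist preserves the pattern of lifts of the twisting curve. If $\Gamma=\Gamma'\times\Gamma''$ and $H=\Gamma'$, every quasi-isometry of the second factor preserves the pattern. If $H$ is finite or of finite index, every quasi-isometry does.

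When $X$ has no real or complex hyperbolic factor, all quasi-isometries are close to isometries \cite{pansu,kl,ef}, and the theorem adds only commensurability. Its substance lies in the other cases.

For most $X$ we prove more. We isolate what is needed of the target pattern.

\begin{defn}
A pair of points of $X$ is {\bf $R$-covered} by a family $\JJ$ if both points lie within distance $R$ of a single member of $\JJ$. The family $\JJ$ is {\bf thin} if for every $R$ there is a $D$ such that every pair of points at distance at least $D$ has a $G$-translate that is not $R$-covered.
\end{defn}

Symmetric patterns for irreducible lattices are thin (Lemma \ref{thin}).

\begin{theorem}\label{oneside}
Suppose that $X$ is not a product of one or more hyperbolic planes. Let $\Gamma_1,\Gamma_2\subset\Isom(X)$ be irreducible lattices, uniform or not. Let $\JJ_1$ be a $\Gamma_1$-invariant family of subsets of $X$ having an unbounded member, and let $\JJ_2$ be a thin $\Gamma_2$-invariant family. Then every quasi-isometry that carries $\JJ_1$ into $\JJ_2$ lies at bounded distance from a commensuration.
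\end{theorem}

For quasiconvex patterns, the theorems of \cite{schwartz2,bm} start from a bijection rather than a quasi-isometry. Recall that the \emph{join} of a limit set is the union of the geodesics with both ends in it. A bijection $\phi$ between two families of subsets is \emph{uniformly proper} if $d(\phi J,\phi J')$ is bounded in terms of $d(J,J')$ and conversely, where $d$ is the least distance between two sets. The following is the main theorem of \cite{bm} with its conditions (1)--(4) removed.

\begin{cor}\label{rk1}
Let $X$ have rank one and dimension at least three. For $i=1,2$, let $H_i$ be an infinite quasiconvex subgroup of infinite index in a uniform lattice $\Gamma_i$, and let $\JJ_i$ be the family of joins of the $\Gamma_i$-translates of its limit set. Then every uniformly proper bijection $\JJ_1\to\JJ_2$ is induced by a commensuration.
\end{cor}

By Theorem \ref{omni}, the group of quasi-isometries preserving a symmetric pattern for $\Gamma$ lies in the commensurator $\Comm(\Gamma)$. For quasiconvex patterns in rank one it is a finite extension of $\Gamma$ (Corollary \ref{commen}). For general subgroups it can be the whole commensurator of an arithmetic lattice (Proposition \ref{example}). Combining our results with \cite{msw}, we obtain quasi-isometric rigidity for graphs of lattices whose edge groups need not be quasiconvex (Theorem \ref{qirig}).

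\subsection{Outline and Sketch}

\noindent{\bf Outline:} Section 2 collects the results we quote and proves that symmetric patterns are thin. Section 3 extracts linear maps from quasi-isometries. Theorems \ref{omni} and \ref{oneside} are proved in Section 4. Section 5 contains the consequences and some questions.

\smallskip

\noindent{\bf Sketch of Proof:} Let $f$ be the given quasi-isometry and let $\Omega$ be the closure of $\Gamma_2f\Gamma_1$.
\begin{enumerate}
\item All elements of $\Omega$ respect the patterns with one constant. By thinness, $\Omega$ cannot contain a whole orbit $G\varphi$. We show that it does contain one unless $f$ is a commensuration.
\item If $f$ is not conformal on some real or complex hyperbolic factor other than $\Hyp^2$, zoom in to obtain a non-conformal linear map $L$. This step goes back to Mostow \cite{mostow} and is used in \cite{schwartz2,bm,biswas}. Limits of homeomorphisms under the two-sided M\"obius action were studied by Ivanov \cite{ivanov}.
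\item The map $L$ conjugates a horospherical group $N$ to itself. Hence the set of positions of $L$ that lie in $\Omega$ is invariant under a unipotent subgroup of $G\times G$, namely the graph of $L$. Ratner's theorem produces an orbit $G\varphi$ in $\Omega$. This replaces both the fixed point arguments of \cite{bm} and the construction of flows in \cite{biswas}, and it does not need the pattern to be discrete.
\item If $f$ is an isometry on one factor, use Ratner's theorem and mixing. Passing from an isometry to a commensuration by Ratner's theorem is a known device; see \cite{eskin,wortman}.
\item On a product of hyperbolic planes there may be no derivative to zoom in on. Here we compose limits of $f$ with $f^{-1}$, and use irreducibility and Mautner's argument to reduce to (4).
\end{enumerate}

\section{Preliminaries}

\noindent{\bf Lattices}\\
Write $X=X^1\times\dots\times X^k$ and $G=G^1\times\dots\times G^k$ for the decompositions into irreducible and simple factors. The group $G$ has trivial center and finite index in $\Isom(X)$. Every automorphism of its Lie algebra $\lieg$ is induced by an isometry. A lattice $\Gamma$ is \emph{irreducible} if $(\Gamma\cap G)G^j$ is dense in $G$ for every $j$. This property passes to subgroups of finite index, and it is automatic if $k=1$.

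\medskip

\noindent{\bf Quasi-isometries and Boundaries}\\
A $K$-quasi-isometry is one whose multiplicative and additive constants are at most $K$. To take limits we replace quasi-isometries by homeomorphisms of an auxiliary manifold.

If $X^j$ has rank one, let $T^j$ be the space of ordered triples of distinct points of $\partial X^j$. Let $c^j\colon T^j\to X^j$ send a triple to the projection of its third point on the geodesic joining the first two. If $X^j$ has higher rank, let $T^j=X^j$ and let $c^j$ be the identity. The product map $c\colon T=\prod T^j\to X$ is continuous, proper, onto and $\Isom(X)$-equivariant. With the compact-open topology, $\Homeo(T)$ is a metrizable topological group.

The next statement combines the splitting and rigidity theorems of Kleiner--Leeb \cite[\S1.1]{kl} and Pansu \cite[Th\'eor\`eme 1]{pansu} with the Morse lemma and the Arzel\`a--Ascoli theorem.

\begin{theorem}\label{qi}
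Each quasi-isometry $q$ of $X$ determines a homeomorphism $\hat q$ of $T$, given by boundary maps on the rank one factors. The map $q\mapsto\hat q$ is an injective homomorphism on the group of quasi-isometries modulo bounded distance, and it extends the action of $\Isom(X)$. Moreover:
\begin{enumerate}
\item For a $K$-quasi-isometry $q$ we have $d(q(c\tau),c(\hat q\tau))\le D(K)$ for all $\tau\in T$.
\item After composition with an isometry permuting the factors, $\hat q$ is a product $(f^1,\dots,f^k)$, where $f^j$ comes from a quasi-isometry of $X^j$. Unless $X^j$ is a real or complex hyperbolic space, $f^j$ is an isometry.
\item If the $q_n$ are $K$-quasi-isometries and $q_n(o)$ is bounded, then a subsequence of $\hat q_n$ converges to $\hat q$ for some quasi-isometry $q$.
\end{enumerate}
\end{theorem}

Let $\QQ=\QQ(X)\subset\Homeo(T)$ be the group of all $\hat q$. It contains $\Isom(X)$, with its usual topology, as a closed subgroup. In rank one, the topology of $\QQ$ is that of uniform convergence on $\partial X$. A {\bf $G$-orbit} will mean a coset $G\varphi\subset\QQ$. Given lattices $\Gamma_1,\Gamma_2$ and $f\in\QQ$, we put
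\[
\Omega(f)=\overline{\Gamma_2f\Gamma_1}\subset\QQ .
\]

\medskip

\noindent{\bf Homogeneous Dynamics}\\
We use the following two theorems.

\begin{theorem}[Howe--Moore \cite{hm}]\label{hm}
If a unitary representation of $G$ has no non-zero vector fixed by a simple factor of $G$, then its matrix coefficients vanish at infinity. In particular, if $\Gamma\subset G$ is an irreducible lattice, then the action of $G$ on $\Gamma\bs G$ is mixing, and every non-compact closed subgroup acts ergodically.
\end{theorem}

\begin{theorem}[Ratner \cite{ratner}]\label{ratner}
Let $Y$ be the quotient of a connected Lie group by a lattice, and let $U$ be a connected subgroup generated by $\Ad$-unipotent one-parameter subgroups. For each $y\in Y$ there is a closed connected subgroup $R\supset U$ such that $\overline{yU}=yR$ and $yR$ carries a finite $R$-invariant measure.
\end{theorem}

We also use the fact that an orbit of a closed subgroup in $\Gamma\bs G$ is closed if it carries a finite invariant measure \cite[Theorem 1.13]{raghunathan}.

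\medskip

\noindent{\bf Thin Patterns}\\
Thinness is unaffected if the members of a family are moved by a uniformly bounded Hausdorff distance.

\begin{lemma}\label{thin}
Every symmetric pattern for an irreducible lattice $\Gamma$ is thin.
\end{lemma}

\begin{proof}
If $\Gamma$ is not uniform, any point has a $G$-translate at distance more than $R$ from $\Gamma o$, and we are done. So let $\Gamma$ be uniform. Replace $\Gamma$ by $\Gamma\cap G$, and each subgroup $H$ by the groups $sHs^{-1}\cap G$, where $s$ runs through coset representatives of $\Gamma\cap G$ in $\Gamma$. This moves the pattern by a bounded amount. We may thus assume that $\Gamma\subset G$. Call the subgroups $H_1,\dots,H_m$.

We claim that for $H=H_i$, no non-zero $F\in L^2(H\bs G)$ is fixed by a simple factor $G^j$. Suppose otherwise. Convolving $F$ with a suitable compactly supported continuous function on $G$, we may assume that $F$ is continuous. It stays $G^j$-invariant because $G^j$ is normal. It also vanishes at infinity, by the Cauchy--Schwarz inequality, because $H\bs G$ covers the compact manifold $\Gamma\bs G$. Hence some $G^j$-orbit in $H\bs G$ has compact closure.

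This closure has the form $H\bs Sg$, where $S$ is the closed subgroup $\overline{HG^j}$. Its image in $\Gamma\bs G$ is compact, and is dense by irreducibility. So $G=\Gamma S$, and Baire's theorem gives $S=G$. Then $H\bs G$ is compact, although $H$ has infinite index. This proves the claim.

Fix $R$, and let $E_i$ be the image in $H_i\bs G$ of the compact set $\{g\in G:d(o,go)\le R\}$. Let $a\in G$, and suppose that all $G$-translates of the pair $(o,ao)$ are $R$-covered. Then for each $g\in G$ there are $\gamma\in\Gamma$ and $i$ such that $H_i\gamma^{-1}g\in E_i\cap E_ia^{-1}$. So the images of the sets $E_i\cap E_ia^{-1}$ cover $\Gamma\bs G$, and
\[
\sum_i\vol(E_i\cap E_ia^{-1})\ \ge\ \vol(\Gamma\bs G).
\]
By the claim and Theorem \ref{hm}, the left side tends to $0$ as $a\to\infty$. Hence $d(o,ao)$ is bounded in terms of $R$.
\end{proof}

Patterns enter the proofs of the main theorems only through the next lemma.

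\begin{lemma}\label{noorbit}
Suppose that $\JJ_1$ has an unbounded member and that $\JJ_2$ is thin. Let $\mathcal S$ be a set of $K$-quasi-isometries, each carrying $\JJ_1$ into $\JJ_2$ with constant $C$. Then the closure of $\{\hat q:q\in\mathcal S\}$ in $\QQ$ contains no $G$-orbit.
\end{lemma}

\begin{proof}
Choose $\tau_0,\tau_1,\ldots\in T$ such that the points $c\tau_n$ lie in one member of $\JJ_1$ and tend to infinity. For $q\in\mathcal S$, the pair $(c\hat q\tau_0,c\hat q\tau_n)$ is $(C+D(K))$-covered by $\JJ_2$. Put $R=C+D(K)+1$. By continuity, $(c\varphi\tau_0,c\varphi\tau_n)$ is $R$-covered for every $\varphi$ in the closure and every $n$.

If the closure contained $G\varphi$, all $G$-translates of these pairs would be $R$-covered. But $d(c\varphi\tau_0,c\varphi\tau_n)\to\infty$, since $c$ is proper and $\varphi$ is a homeomorphism. This contradicts thinness.
\end{proof}

\section{Differentiability Principles and Linear Maps}

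In this section $X=X'\times X''$ and $G=G'\times G''$, where $X'$ is a real or complex hyperbolic space of real dimension at least three. We allow $X''$ to be a point.

\subsection{Differentiability Principles}
Fix distinct points $0,\infty\in\partial X'$. Let $a_t\in G'$ be the transvections along the geodesic from $0$ to $\infty$, and let $N\subset G'$ be the horospherical subgroup fixing $\infty$. We identify $N$ with $\partial X'\setminus\{\infty\}$ by $n\mapsto n\cdot0$. Thus $N$ is a Euclidean space or a Heisenberg group, and $a_t$ acts on it by the dilation $n\mapsto a_tna_{-t}$, which is expanding for $t>0$.

A {\bf linear map} is a continuous automorphism of $N$ that commutes with the dilations. We extend it to $\partial X'$ by fixing $\infty$. A {\bf similarity} is the boundary map of an isometry of $X'$ fixing $0$ and $\infty$.

Boundary maps of quasi-isometries are quasiconformal, and so they have the following properties. See \cite{gehring,mostow} for the real case and \cite{pansu,kr,cc} for the complex case.

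\begin{theorem}\label{diff}
Let $f$ be the boundary map of a quasi-isometry of $X'$, with $f(\infty)=\infty$.
\begin{enumerate}
\item The maps $f$ and $f^{-1}$ preserve the null sets of $N$.
\item For almost every $\xi\in N$, the maps $a_t\circ f(\xi)^{-1}\circ f\circ\xi\circ a_{-t}$ converge on $N$, as $t\to\infty$, to a linear map $Df(\xi)$.
\item If $Df(\xi)$ is a similarity for almost every $\xi$, then $f$ is the boundary map of an isometry.
\end{enumerate}
\end{theorem}

We need to zoom in while controlling the position of the limit relative to both lattices.

\begin{lemma}[Generic Zoom-in]\label{zoom}
Let $\Gamma_1,\Gamma_2\subset G$ be irreducible lattices, and let $f=(f',f'')\in\QQ$ satisfy $f'(\infty)=\infty$. For almost every $\xi\in N$, the map $\varphi=(Df'(\xi),f'')$ lies in $\QQ$, and there are $g,h\in G$ such that
\[
h\varphi g^{-1}\in\Omega(f),\qquad \overline{\Gamma_1gN}=\overline{\Gamma_2hN}=G .
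\]
\end{lemma}

\begin{proof}
Call $x\in G$ \emph{$i$-generic} if the trajectory $\Gamma_ixa_{-t}$, $t\ge0$, is equidistributed for the Haar probability measure on $\Gamma_i\bs G$. By Theorem \ref{hm} and Birkhoff's theorem, almost every $x$ is $i$-generic.

Let $P$ be the product of $G''$ with the stabilizer of $0$ in $G'$. For $p\in P$, the elements $a_tpa_{-t}$ converge as $t\to\infty$. Since Haar measure is $G$-invariant, it follows that $xp$ is $i$-generic whenever $x$ is. The set $NP$ is open in $G$, and Haar measure on it is in the product measure class. By Fubini's theorem, almost every $\xi\in N$ is therefore $i$-generic. By Theorem \ref{diff}, for almost every $\xi$ the map $Df'(\xi)$ exists, $\xi$ is $1$-generic, and $f'(\xi)$ is $2$-generic. Fix such a $\xi$.

Put $g_t=\xi a_{-t}$, $h_t=f'(\xi)a_{-t}$ and $f_t=h_t^{-1}fg_t$. The $f_t$ come from quasi-isometries with uniform constants. Their $X''$-component is $f''$, and their $X'$-component converges on $N$ to $Df'(\xi)$. By Theorem \ref{qi}(1) these quasi-isometries move $o$ a bounded amount. So Theorem \ref{qi}(3) shows that $\varphi\in\QQ$ and that $f_t\to\varphi$ in $\QQ$.

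Consider the time averages of the curve $(\Gamma_1g_t,\Gamma_2h_t)$ in $\Gamma_1\bs G\times\Gamma_2\bs G$. Both marginals converge to Haar measure. Hence a subsequence of the averages converges to a probability measure $\nu$ whose marginals are Haar measure. As $N$ acts ergodically, Haar-almost every point of $\Gamma_i\bs G$ has dense $N$-orbit. So the support of $\nu$ contains a point $(\Gamma_1g,\Gamma_2h)$ both of whose coordinates have dense $N$-orbits.

The curve accumulates at this point. Thus there are $t_n\to\infty$, $\gamma_n\in\Gamma_1$ and $\lambda_n\in\Gamma_2$ with $\gamma_ng_{t_n}\to g$ and $\lambda_nh_{t_n}\to h$. Then
\[
\lambda_nf\gamma_n^{-1}=(\lambda_nh_{t_n})\,f_{t_n}\,(\gamma_ng_{t_n})^{-1}\longrightarrow h\varphi g^{-1}.\qedhere
\]
\end{proof}

\subsection{Linear Maps}
A linear map $L$ satisfies $L\circ n=L(n)\circ L$ on $\partial X'$ for all $n\in N$. Only similarities share this property with an isometry.

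\begin{lemma}\label{linear}
Let $L$ be a linear map. If there is an isometry $\sigma$ of $X$ with $\sigma n\sigma^{-1}=L(n)$ for all $n\in N$, then $L$ is a similarity.
\end{lemma}

\begin{proof}
Since $\sigma$ normalizes $N$, it normalizes $G'$ and induces an isometry $\sigma'$ of $X'$. This isometry fixes $\infty$, the only fixed point of $N$. Put $m=\sigma'(0)\in N$. Then $s=m^{-1}\sigma'$ is a similarity, and it acts on $N$ by conjugation. So $L(n)=m\,s(n)\,m^{-1}$.

Both $L$ and $s$ commute with dilations, and hence so does conjugation by $m$. This means that $m$ and $a_{-t}ma_t$ induce the same inner automorphism of $N$ for all $t$. Letting $t\to\infty$, we see that this automorphism is trivial. Thus $L=s$.
\end{proof}

\section{Pattern Rigidity}

In this section $\Gamma_1,\Gamma_2$ are irreducible lattices. Replacing $\Gamma_i$ by $\Gamma_i\cap G$ does not change the set of commensurations, and only shrinks the closures that we consider. So we assume that $\Gamma_i\subset G$. For an isometry $s$, we may also replace $(f,\Gamma_2)$ by $(sf,s\Gamma_2s^{-1})$. This replaces $\Omega(f)$ by $s\Omega(f)$, and takes $G$-orbits to $G$-orbits.

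\subsection{Scattering}
The aim of this subsection is Theorem \ref{scatter}. It plays the part that Schwartz's Scattering Lemma plays in \cite{schwartz2,bm}.

\begin{lemma}\label{sym}
Let $\Omega\subset\QQ$ be closed, with $\Gamma_2\Omega\Gamma_1=\Omega$. Let $\varphi\in\QQ$, and let $U\subset G\times G$ be a connected subgroup generated by $\Ad$-unipotent one-parameter subgroups, such that $b\varphi a^{-1}=\varphi$ for all $(a,b)\in U$. Write $p_1,p_2$ for the projections of $G\times G$. Suppose that $g,h\in G$ satisfy
\[
h\varphi g^{-1}\in\Omega,\qquad \overline{\Gamma_1g\,p_1(U)}=\overline{\Gamma_2h\,p_2(U)}=G.
\]
Then either $\Omega$ contains a $G$-orbit, or there is an isometry $\sigma$ such that $b=\sigma a\sigma^{-1}$ for all $(a,b)\in U$ and $h\sigma g^{-1}$ is a commensuration.
\end{lemma}

\begin{proof}
The set
\[
Z=\{(\Gamma_1x_1,\Gamma_2x_2):x_2\varphi x_1^{-1}\in\Omega\}\subset\Gamma_1\bs G\times\Gamma_2\bs G
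\]
is well defined, closed and $U$-invariant. It contains $y=(y_1,y_2)=(\Gamma_1g,\Gamma_2h)$. By Theorem \ref{ratner}, $Z$ contains $\overline{yU}=yR$, where $R\supset U$ is closed and connected and $yR$ carries a finite invariant measure. Let $\lier$ be the Lie algebra of $R$.

We first show that $p_i(R)=G$. Let $R_i$ be the closure of $p_i(R)$. The projection of the measure to $\Gamma_i\bs G$ is $R_i$-invariant and is carried by $y_iR_i$. So this orbit is closed. It is also dense, because it contains $y_ip_i(U)$. By Baire's theorem, $R_i=G$. Thus $p_i(\lier)$ is invariant under a dense subgroup of $G$, and so is an ideal. Then $p_i(R)$ is a product of simple factors. Being dense, it equals $G$.

It follows that $\lier\cap(0\oplus\lieg)$ is an ideal of $0\oplus\lieg$. If it is non-zero, then $R$ contains $1\times G^j$ for some $j$. By irreducibility $Z$ then contains $\{y_1\}\times\Gamma_2\bs G$, which says that $G\varphi g^{-1}\subset\Omega$.

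If the ideal is zero, $\lier$ is the graph of an automorphism of $\lieg$. So $R=\{(a,\sigma a\sigma^{-1}):a\in G\}$ for some isometry $\sigma$. The stabilizer of $y$ in $R\cong G$ is $g^{-1}\Gamma_1g\cap\sigma^{-1}h^{-1}\Gamma_2h\sigma$, and it is a lattice. Hence it has finite index in both groups, and $h\sigma g^{-1}$ is a commensuration.
\end{proof}

The next proposition applies in particular to isometries, and to products in which one component is an isometry.

\begin{prop}\label{onefactor}
Suppose that $f\in\QQ$ conjugates a simple factor $G'$ of $G$ onto a simple factor of $G$. Then either $f$ is a commensuration or $\Omega(f)$ contains a $G$-orbit.
\end{prop}

\begin{proof}
Apply Lemma \ref{sym} with $\Omega=\Omega(f)$, $\varphi=f$, $g=h=1$ and $U=\{(a,faf^{-1}):a\in G'\}$. The density hypothesis holds by irreducibility. We may assume that the second alternative occurs. So there is a commensuration $\sigma$ such that $\psi=\sigma^{-1}f$ commutes with $G'$. If $\psi=1$ we are done. Suppose that $\psi\ne1$.

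The group $\Gamma=\Gamma_1\cap\sigma^{-1}\Gamma_2\sigma$ is an irreducible lattice. The closed set $\Omega'=\sigma^{-1}\Omega(f)$ contains $\psi$ and satisfies $\Gamma\Omega'\Gamma=\Omega'$. So it contains $x^{-1}\psi x$ for all $x\in G'\Gamma$. By density,
\begin{equation}\label{conj}
x^{-1}\psi x\in\Omega'\quad\text{for all }x\in G.
\end{equation}

Write $\psi=\hat p$. Since $\psi\neq1$, there are $x_n\in G$ with $d(p(x_no),x_no)\to\infty$. Choose $u_n\in G$ with $u_no=x_n^{-1}p(x_no)$, so that $u_n\to\infty$. Write
\[
x_n^{-1}\psi x_n=u_n\psi_n .
\]
The $\psi_n$ come from quasi-isometries that fix $o$ and have uniform constants. After passing to a subsequence, $\psi_n\to\psi_\infty\in\QQ$.

Let $x\in G$. For any neighborhood $O$ of $1$, mixing on $\Gamma\bs G$ shows that $\Gamma Ou_n$ meets $\Gamma xO$ for all large $n$. Hence there are $\epsilon_n\to1$ in $G$ and $\gamma_n\in\Gamma$ with $\gamma_n\epsilon_n^{-1}u_n\to x$. By \eqref{conj}, $\Omega'$ contains
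\[
\gamma_n(x_n\epsilon_n)^{-1}\psi(x_n\epsilon_n)=(\gamma_n\epsilon_n^{-1}u_n)\,\psi_n\,\epsilon_n\longrightarrow x\psi_\infty .
\]
Thus $G\psi_\infty\subset\Omega'$, and so $G\sigma\psi_\infty\subset\Omega(f)$.
\end{proof}

\begin{theorem}[Scattering]\label{scatter}
Suppose that $X$ is not a product of one or more hyperbolic planes. Then for every $f\in\QQ$, either $f$ is a commensuration or $\Omega(f)$ contains a $G$-orbit.
\end{theorem}

\begin{proof}
We may assume that $f$ preserves each factor. Write $X=X'\times X''$ and $f=(f',f'')$, where $X'$ is an irreducible factor other than $\Hyp^2$. If $f'$ is an isometry, Proposition \ref{onefactor} applies.

Otherwise, by Theorem \ref{qi}(2), we are in the setting of Section 3, and we may assume that $f'(\infty)=\infty$. By Theorem \ref{diff}(3), the set of $\xi$ for which $L=Df'(\xi)$ is not a similarity has positive measure. Choose such a $\xi$ for which Lemma \ref{zoom} holds, and let $\varphi=(L,f'')$, $g$ and $h$ be as in that lemma.

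The group $U=\{(n,L(n)):n\in N\}$ is connected and unipotent. Both its projections equal $N$, and $L(n)\varphi n^{-1}=\varphi$ for all $n\in N$. So Lemma \ref{sym} applies to $\Omega(f)$. Its second alternative is excluded by Lemma \ref{linear}.
\end{proof}

\subsection{Products of Hyperbolic Planes}
A quasisymmetric map of the circle can be singular, and then Section 3 has no analogue. We use instead the way an irreducible lattice ties the factors together. The price is that $f^{-1}$ enters. Put
\[
\Theta(f)=\overline{\Gamma_2\,f\,\Gamma_1\,f^{-1}\,\Gamma_2}\subset\QQ .
\]

\begin{prop}\label{planes}
Suppose that $X$ has $k\ge2$ irreducible factors and that $\Gamma_1,\Gamma_2$ are uniform. Then for every $f\in\QQ$, either $f$ is a commensuration or one of $\Omega(f)$, $\Theta(f)$ contains a $G$-orbit.
\end{prop}

\begin{proof}
Replacing $(f,\Gamma_2)$ by $(sf,s\Gamma_2s^{-1})$ conjugates $\Theta(f)$ by $s$. So we may assume that $f$ preserves each factor. The same is then true of all elements of $\Omega=\Omega(f)$ and $\Theta=\Theta(f)$. Assume that $\Theta$ contains no $G$-orbit.

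Write $X'=X^1$ and $X''=X^2\times\dots\times X^k$, and use primes for the corresponding components of groups and maps. Put $I'=\Isom(X')$ and $I''=\Isom(X'')$. The coset spaces $I'\bs\QQ(X')$ and $I''\bs\QQ(X'')$ are Hausdorff, and carry continuous right actions of $G'$ and $G''$. Let
\[
W=\{(I'\varphi',I''\varphi''):\varphi\in\Omega\},
\]
and let $B'$ and $B''$ be the two projections of $W$.

Since $\Gamma_2$ is uniform, Theorem \ref{qi}(3) gives $\Omega=\Gamma_2\Omega_0$ with $\Omega_0$ compact. So $W$, $B'$ and $B''$ are compact and metrizable. They are invariant under $\Gamma_1$. As $\Gamma_1$ projects densely to $G'$ and to $G''$, the set $B'$ is $G'$-invariant and $B''$ is $G''$-invariant.

\smallskip
\noindent{\bf Step 1: $W$ is a graph.}
Suppose that $\varphi,\psi\in\Omega$ satisfy $I'\varphi'=I'\psi'$. The map $\chi=\psi\varphi^{-1}$ lies in $\Theta$, and $\chi'$ is an isometry. Also $\overline{\Gamma_2\chi\Gamma_2}\subset\Theta$ contains no $G$-orbit. By Proposition \ref{onefactor}, applied with both lattices equal to $\Gamma_2$, the map $\chi$ is an isometry. Hence $I''\varphi''=I''\psi''$.

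Thus $W$ is the graph of a surjection $\theta\colon B'\to B''$. This map is continuous because $W$ is compact, and it satisfies
\begin{equation}\label{equiv}
\theta(b\gamma')=\theta(b)\gamma''\qquad(b\in B',\ \gamma\in\Gamma_1).
\end{equation}

\smallskip
\noindent{\bf Step 2: A simple factor acts trivially on $B''$.}
Let $\rho\colon G''\to\Homeo(B'')$ be the continuous homomorphism given by $\rho(x)b=bx^{-1}$. Choose distinct $\gamma_n\in\Gamma_1$ with $\gamma_n'\to1$. Since $\Gamma_1$ is discrete, $\gamma_n''\to\infty$. The action of $\gamma_n'$ on $B'$ tends uniformly to the identity. As $\theta$ is onto and uniformly continuous, \eqref{equiv} gives $\rho(\gamma_n'')\to1$.

Now we use Mautner's argument. Take Cartan decompositions $\gamma_n''=k_nb_nl_n$, with $k_n,l_n$ in a maximal compact subgroup and $b_n\to\infty$ in a closed Weyl chamber. Pass to a subsequence along which $k_n$ and $l_n$ converge and some simple root tends to infinity on $\log b_n$. Then $\rho(b_n)$ converges in $\Homeo(B'')$. Moreover, the corresponding root subgroup lies in a simple factor $G^j$ of $G''$, and contains an element $u\ne1$ with $b_n^{-1}ub_n\to1$. Therefore
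\[
\rho(u)=\rho(b_n)\,\rho(b_n^{-1}ub_n)\,\rho(b_n)^{-1}\longrightarrow1 .
\]
So $u$ lies in the kernel of $\rho$. Since $G^j$ is simple, all of $G^j$ does.

\smallskip
\noindent{\bf Step 3: Conclusion.}
By Step 2, $I''f''x=I''f''$ for all $x\in G^j$. As $f$ preserves the factors, this means that $fG^jf^{-1}\subset\Isom(X^j)$. A continuous injective homomorphism $G^j\to\Isom(X^j)$ has image $G^j$. So $f$ normalizes $G^j$, and Proposition \ref{onefactor} finishes the proof.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{oneside}]
Let $q$ be a $K$-quasi-isometry that carries $\JJ_1$ into $\JJ_2$ with constant $C$. By invariance of the two families, every element of $\Gamma_2q\Gamma_1$ has the same property, with the same constants. By Lemma \ref{noorbit}, $\Omega(\hat q)$ contains no $G$-orbit. By Theorem \ref{scatter}, $\hat q$ is a commensuration. It lies at bounded distance from $q$ by Theorem \ref{qi}(1).
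\end{proof}

\begin{proof}[Proof of Theorem \ref{omni}]
The members of $\JJ_1$ and $\JJ_2$ are unbounded, and $\JJ_2$ is thin by Lemma \ref{thin}. If $X$ is not a product of hyperbolic planes, we apply Theorem \ref{oneside}.

Otherwise $k\ge2$. Let $q$ pair the patterns, and let $\bar q$ be a coarse inverse. As above, $\Omega(\hat q)$ contains no $G$-orbit. The maps $\lambda q\gamma\bar q\lambda'$, with $\lambda,\lambda'\in\Gamma_2$ and $\gamma\in\Gamma_1$, are quasi-isometries that carry $\JJ_2$ into itself, all with the same constants. By Lemma \ref{noorbit}, $\Theta(\hat q)$ contains no $G$-orbit either. So $\hat q$ is a commensuration by Proposition \ref{planes}.
\end{proof}

\section{Consequences and Questions}

\subsection{Rank One Symmetric Spaces}
We use a theorem of Mj \cite[Theorem 3.5]{mj-rel}: in the situation of Corollary \ref{rk1}, for every uniformly proper bijection $\phi\colon\JJ_1\to\JJ_2$ there are a quasi-isometry $q$ and a constant $C$ such that $q(J)$ lies in the $C$-neighborhood of $\phi(J)$ for all $J\in\JJ_1$.

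\begin{proof}[Proof of Corollary \ref{rk1}]
By quasiconvexity, $\JJ_i$ is at bounded Hausdorff distance from the symmetric pattern of $H_i$. So Theorem \ref{oneside} applies to $q$. It gives a commensuration $g$ that maps the limit set of each $J$ into that of $\phi(J)$. Hence $gJ\subset\phi(J)$. In the same way, $\phi^{-1}$ gives an isometry $g'$ with $g'\phi(J)\subset J$.

Thus $g'g$ maps each translate of the limit set of $H_1$ into itself. This limit set is a proper closed subset of $\partial X$, so every open subset of $\partial X$ contains one of its $\Gamma_1$-translates. It follows that $g'g=1$, and so $gJ=\phi(J)$ for all $J$.
\end{proof}

Theorem \ref{scatter} also has a consequence that mentions no subgroup. It strengthens the boundary form of pattern rigidity \cite[Corollary 1.6]{biswas}, since the pairs of points lying in a common limit set of a quasiconvex pattern do not form a dense set.

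\begin{cor}
Let $X$ have rank one and dimension at least three, and let $\Gamma_1,\Gamma_2$ be lattices. Let $f$ be the boundary map of a quasi-isometry that is not at bounded distance from a commensuration. Then for \emph{every} pair of distinct points $\xi,\eta\in\partial X$, the set $\Gamma_2f\Gamma_1(\xi,\eta)$ is dense in $\partial X\times\partial X$.
\end{cor}

\begin{proof}
Its closure contains $G(\varphi\xi,\varphi\eta)$ for some $\varphi\in\QQ$, and $G$ is transitive on pairs of distinct boundary points.
\end{proof}

\subsection{The Pattern-Preserving Group}
Once the constants are fixed, there are essentially only finitely many pairings.

\begin{prop}\label{finite}
Let $\Gamma_1,\Gamma_2$ be irreducible uniform lattices with symmetric patterns $\JJ_1,\JJ_2$, and let $C\ge0$. The isometries that carry $\JJ_1$ into $\JJ_2$ with constant $C$ lie in finitely many cosets $\Gamma_2g$.
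\end{prop}

\begin{proof}
Let $E$ be the closure of this set of isometries. Then $\Gamma_2E\Gamma_1=E$, and $E$ contains no $G$-orbit by Lemmas \ref{thin} and \ref{noorbit}. By Proposition \ref{onefactor}, $E$ consists of commensurations. Since $\Gamma_2$ is uniform, it suffices to show that $E$ is discrete.

Suppose that $g_n\to g$ in $E$ with $g_n\neq g$. Put $\Gamma=\Gamma_1\cap g^{-1}\Gamma_2g\cap G$ and $F=g^{-1}E$. Then $\Gamma$ is a uniform lattice, and $F$ is a closed subset of $\Comm(\Gamma)$ with $\Gamma F\Gamma=F$. The elements $e_n=g^{-1}g_n\in F$ are non-trivial and tend to $1$.

A non-trivial isometry of $X$ has unbounded displacement. So for large $n$ there is a point $x_n$ with $d(x_n,e_nx_n)=1$. Choose $\gamma_n\in\Gamma$ so that $\gamma_nx_n$ is bounded. A subsequence of $\gamma_ne_n\gamma_n^{-1}$ converges to some $u\in F\cap G$ with $u\neq1$. The characteristic polynomial of $\Ad u$ is the limit of those of $\Ad e_n$, so $u$ is unipotent.

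Hence some sequence of $G$-conjugates of $u$ tends to $1$. By cocompactness, so does some sequence of $\Gamma$-conjugates. These are non-trivial elements of $\Gamma u\Gamma$. But $\Gamma u\Gamma$ is a finite union of cosets of $\Gamma$, and so is closed and discrete. This is a contradiction.
\end{proof}

Let $PP(\JJ)\subset\QQ$ be the group of classes of quasi-isometries that pair $\JJ$ with itself.

\begin{cor}\label{commen}
Let $X\ne\Hyp^2$, and let $\JJ$ be a symmetric pattern for an irreducible uniform lattice $\Gamma$. Then $\Gamma\subset PP(\JJ)\subset\Comm(\Gamma)$. The index of $\Gamma$ in $PP(\JJ)$ is finite if $\Gamma$ is not arithmetic, or if $X$ has rank one and the subgroups defining $\JJ$ are quasiconvex.
\end{cor}

\begin{proof}
The inclusions follow from Theorem \ref{omni}. If $\Gamma$ is not arithmetic, it has finite index in $\Comm(\Gamma)$ by Margulis' theorem \cite[Chapter IX]{margulis}. In the quasiconvex case, each member of $\JJ$ is within a fixed Hausdorff distance $C_0$ of the join of its limit set. An isometry in $PP(\JJ)$ maps joins into joins, and so carries $\JJ$ into itself with constant $2C_0$. Now apply Proposition \ref{finite}.
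\end{proof}

For general subgroups the upper bound is attained. So for arithmetic $\Gamma$ the finite index conclusion can fail.

\begin{prop}\label{example}
Let $X$ have rank one and dimension at least three. Every uniform lattice $\Gamma$ has an infinite subgroup $H$ of infinite index whose symmetric pattern $\JJ$ satisfies $PP(\JJ)=\Comm(\Gamma)$.
\end{prop}

\begin{proof}
The group $\Comm(\Gamma)$ is countable. List the cosets of $\Gamma$ in it as $\Gamma g_j$, with $g_0=1$. Choose pairwise disjoint non-empty open sets $U_j,V_j$ inside a proper closed ball $B\subset\partial X$. Pairs of fixed points of loxodromic elements of $\Gamma$ are dense. So there is such an element $\gamma_j$ with attracting point in $V_j$ and repelling point in $g_jU_j$. For a large exponent $n_j$, the element $s_j=\gamma_j^{n_j}g_j$ maps $\partial X\setminus U_j$ into $V_j$.

By ping-pong, the $s_j$ freely generate a group $S$ whose non-trivial elements map $\partial X\setminus B$ into $B$. Put $H=S\cap\Gamma$. This group is infinite because it contains $s_0$. It has infinite index because it contains no non-trivial power of a loxodromic element with a fixed point outside $B$.

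The group $s_jHs_j^{-1}=S\cap s_j\Gamma s_j^{-1}$ is commensurable with $H$. So $s_jHo$ is at finite Hausdorff distance from $Ho$. If $g\in\Comm(\Gamma)$, then $\Gamma g\Gamma$ is a union of finitely many cosets $\Gamma s_j$. Each set $g\gamma Ho$ thus has the form $\gamma's_jHo$, with $\gamma'\in\Gamma$ and $j$ in a fixed finite set. Hence $g$ carries $\JJ$ into itself, and so does $g^{-1}$. The reverse inclusion is part of Corollary \ref{commen}.
\end{proof}

\subsection{Quasi-isometric Rigidity}

\begin{prop}\label{action}
Let $X\neq\Hyp^2$, and let $\JJ$ be a symmetric pattern for an irreducible uniform lattice $\Gamma$. Suppose that a group $\Delta$ has a proper cobounded quasi-action on $X$ by quasi-isometries that carry $\JJ$ into itself with a uniform constant. Then there is a homomorphism $\Delta\to\Isom(X)$ with finite kernel whose image is commensurable with $\Gamma$.
\end{prop}

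\begin{proof}
Each element of $\Delta$ pairs $\JJ$ with itself. By Theorems \ref{omni} and \ref{qi}(1), the quasi-action is at uniformly bounded distance from an isometric action. This action is proper and cocompact, so it has finite kernel and its image $\Delta'$ is a uniform lattice. The elements of $\Delta'$ carry $\JJ$ into itself with a uniform constant. By Proposition \ref{finite}, $\Delta'\cap\Gamma$ has finite index in $\Delta'$. It is therefore a lattice, and has finite index in $\Gamma$ as well.
\end{proof}

Mosher, Sageev and Whyte \cite{msw} consider graphs of groups satisfying the following hypotheses; we refer to their paper for the terminology.
\begin{enumerate}
\item The graph of groups is of finite type, irreducible and of finite depth.
\item No depth zero raft is a line.
\item The depth zero vertex groups are coarse Poincar\'e duality groups.
\item The crossing graph condition holds at each one vertex raft of depth zero.
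\item All vertex and edge groups are of coarse finite type.
\end{enumerate}
Their Theorem 1.5 says that a finitely generated group quasi-isometric to the fundamental group of such a graph of groups is itself the fundamental group of one. Their Theorem 1.6 says that a quasi-isometry between two such trees of spaces takes each vertex or edge space to within uniformly bounded Hausdorff distance of a vertex or edge space, and that every vertex or edge space arises in this way.

\begin{theorem}\label{qirig}
Let $\GG$ be a finite graph of groups, with at least one edge, that satisfies {\rm (1)--(5)}. Suppose that each vertex group is an irreducible uniform lattice of isometries of a symmetric space of noncompact type other than $\Hyp^2$. Suppose also that each edge group is infinite and has infinite index in the adjacent vertex groups.

Then every finitely generated group $\Delta$ quasi-isometric to $\pi_1\GG$ is the fundamental group of a graph of groups $\GG'$ satisfying {\rm (1)--(5)}, in which each depth zero vertex group is, modulo a finite normal subgroup, commensurable with a vertex group of $\GG$.
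\end{theorem}

\begin{proof}
The quoted theorems give $\GG'$, and a quasi-isometry $\XX'\to\XX$ between the trees of spaces that coarsely respects vertex and edge spaces. Let $w$ be a depth zero vertex for $\GG'$. The space $\XX'_w$ is maximal under coarse inclusion, and no edge space of $\XX$ is. So $\XX'_w$ corresponds to a vertex space $\XX_v$. The stabilizer $\Delta_w$ therefore quasi-acts on $\XX$ coarsely preserving $\XX_v$, and the induced quasi-action on $\XX_v$ is proper and cobounded.

Let $e$ be an edge at $v$ and let $\delta\in\Delta_w$. The set $\delta\XX_e$ lies in a uniform neighborhood of $\XX_v$, and is uniformly Hausdorff close to some vertex or edge space $\XX_a$. Here $a\neq v$, because the edge group has infinite index. Let $e'$ be the edge at $v$ in the direction of $a$. Every path from $\XX_a$ to $\XX_v$ meets $\XX_{e'}$, so $\delta\XX_e$ lies in a uniform neighborhood of $\XX_{e'}$.

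Thus $\Delta_w$ carries the symmetric pattern of the edge groups at $v$ into itself with a uniform constant. Now apply Proposition \ref{action}.
\end{proof}

\subsection{Questions}
Proposition \ref{planes} uses the inverse of the quasi-isometry, and so does not answer the following.

\begin{question}
Do Theorems \ref{oneside} and \ref{scatter} hold for irreducible lattices in a product of two or more hyperbolic planes?
\end{question}

For quasiconvex subgroups, the Morse lemma makes the constant $C$ automatically uniform over the pattern. For other subgroups, uniformity is a hypothesis that our proof uses.

\begin{question}
Let $H$ be an infinite normal subgroup of infinite index in a uniform lattice of isometries of $\Hyp^n$, $n\ge3$. Suppose that a quasi-isometry moves the single orbit $Ho$ a finite Hausdorff distance. Must it be at bounded distance from an isometry?
\end{question}

Finally, our arguments depend on homogeneity. They say nothing about pattern rigidity for closed manifolds of variable negative curvature, for which see \cite{mj-hs}.

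\end{document}
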